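\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cs}{\operatorname{cs}}

\begin{document}

\title[Non-minimal Yang--Mills connections]{Non-minimal Yang--Mills connections on four-manifolds without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Yang--Mills equation
\[ d_A^*F_A=0 \]
on the trivial $\SU$-bundle over a closed oriented four-manifold $M$ with $b^+(M)=0$. If $H_1(M;\Z)\neq0$, we show that for every Riemannian metric there is an irreducible solution which is neither self-dual nor anti-self-dual. It is obtained from a minimax principle for instanton--anti-instanton pairs, whose attraction keeps the energy below the level at which compactness is lost. We then prove the same for an open and dense set of metrics when $M$ is simply connected and $b_2(M)\geq2$. No symmetry or curvature condition is imposed.
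\end{abstract}
\maketitle

\section{Introduction and main results}
Let $(M,g)$ be a closed, connected, oriented Riemannian four-manifold, and consider on the trivial $\SU$-bundle over $M$ the Yang--Mills equation
\begin{equation}\label{eq:ym}
 d_A^*F_A=0,\qquad F_A=dA+A\wedge A,\qquad A\in\Omega^1(M;\mathfrak{su}(2)).
\end{equation}
This is the Euler--Lagrange equation of the energy
\[ J(A)=\int_M|F_A|^2\,dV_g, \]
where $|\zeta|^2=-\frac12\operatorname{tr}\zeta^2$ on $\mathfrak{su}(2)$. On a bundle with second Chern number $k$, the self-dual and anti-self-dual parts of the curvature satisfy
\begin{equation}\label{eq:cw}
 \|F_A^-\|_2^2-\|F_A^+\|_2^2=k\,c_\infty,\qquad c_\infty:=4\pi^2 .
\end{equation}
Hence self-dual and anti-self-dual connections minimize $J$, and on the trivial bundle they are flat. We ask whether \eqref{eq:ym} has a solution which is not flat, and therefore not minimal.

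If the intersection form of $M$ is indefinite, linear theory answers this question. There is then a non-torsion class $e\in H^2(M;\Z)$ with $e^2=0$ (see \cite[Chapter V]{Se}), and the harmonic representative of $e$ yields an abelian solution on $L\oplus L^{-1}$, where $c_1(L)=e$. Since \eqref{eq:ym} does not depend on the orientation, what remains is the case
\begin{itemize}
 \item[(A)] $b^+(M)=0$, that is, every harmonic $2$-form is anti-self-dual.
\end{itemize}
Under (A), a solution of \eqref{eq:ym} with holonomy in a circle subgroup has $F_A^+=0$, and is flat by \eqref{eq:cw}. So every nonflat solution is \emph{irreducible}, in the sense that its holonomy lies in no such subgroup.

Whether irreducible non-minimal solutions exist is an old question of gauge theory. On the round sphere $S^4$ it was answered by Sibner, Sibner and Uhlenbeck \cite{SSU}, who worked with connections invariant under a circle action. Further solutions on $S^4$ are due to Sadun and Segert \cite{SS} and to Bor \cite{Bo}. Parker \cite{Pa} and Wang \cite{Wa} treated symmetric metrics on $S^4$, $S^1\times S^3$ and $S^2\times S^2$, and Gritsch \cite{Gr} considered a family of manifolds with $\SU$-invariant metrics. All these constructions rely on isometries. For general metrics, Taubes \cite{T84,T88} developed a minimax theory and described the failure of the Palais--Smale condition: energy may escape into bubbles, which are Yang--Mills connections on $S^4$. More recently, Gursky, Kelleher and Streets \cite{GKS} proved that a non-minimal bubble has energy at least $(|k|+2)c_\infty$. Dayaprema and Waldron \cite{DW} deduced that on $S^4$ the corresponding sublevel sets retract onto the minimizers. However, we know of no closed four-manifold on which an irreducible non-minimal $\SU$ solution has been shown to exist for all metrics, or for a dense set of metrics.

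Our aim is to obtain such solutions by a method from the theory of scalar field equations. Building on work of Bahri and Li \cite{BL}, \'Ev\'equoz and Weth \cite{EW} solved $-\Delta u+a(x)u=f(x,u)$ on $\R^N$ in a situation where no ground state need exist. They combined three facts. Every nontrivial solution of the limit problem, other than a ground state, has at least twice the ground-state energy. A suitable family of pairs of ground states stays strictly below this threshold, because the attraction within a pair outweighs all errors, including the one caused by the finite-dimensional negative space of $-\Delta+a$. Finally, a degree prevents the family from being deformed to the lowest level. Applied to \eqref{eq:ym}, this scheme gives the following result.

\begin{thm}\label{thm:1}
 Assume (A) and $H_1(M;\Z)\neq0$. Then, for every Riemannian metric on $M$, equation \eqref{eq:ym} has a smooth irreducible solution $A$ with
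 \[ 0<J(A)<2c_\infty . \]
 This solution is neither self-dual nor anti-self-dual.
\end{thm}

Together with the abelian solutions above, this settles the existence question for manifolds with nonzero first homology: \emph{on every closed oriented Riemannian four-manifold with $H_1(M;\Z)\ne0$, the trivial $\SU$-bundle carries a non-minimal Yang--Mills connection.} Theorem \ref{thm:1} applies, for instance, to $S^1\times Y$ for every rational homology three-sphere $Y$, to all complex surfaces of class VII, and to all rational homology four-spheres which are not integral homology spheres. The hypothesis on $H_1$ cannot simply be omitted, since by \cite{GKS} the round sphere has no solution with $0<J(A)<2c_\infty$.

In our pairs, one member is an exact instanton on $M$, which exists by (A). The other is a highly concentrated anti-instanton travelling around a loop. It need not be close to an exact solution on $M$, since the harmonic $2$-forms may obstruct this. As with the negative space in \cite{EW}, the resulting cost is of lower order than the attraction. The role of the degree is taken by the second Chern class of a bundle over $M\times S^1$. In contrast to the scalar case, the sign of the interaction depends on a relative orientation, which must be chosen continuously along the loop. This interaction, and its use to restore compactness, are due to Taubes \cite{T82b,T84}; see also Manton \cite{Ma} for noncontractible loops of gauge fields.

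On a simply connected manifold we let the anti-instanton travel over a two-sphere instead. Here we need a condition on the metric.
\begin{itemize}
 \item[(T)] There is $e\in H^2(M;\Z)$ with $e^2=-1$ whose harmonic representative is transverse to the zero section of $\Lambda^-$.
\end{itemize}

\begin{thm}\label{thm:2}
 Assume (A), and let $M$ be simply connected with $b_2(M)\geq2$. Then the metrics satisfying (T) form an open and dense set in the $C^\infty$ topology, and the conclusion of Theorem \ref{thm:1} holds for each of them.
\end{thm}

This covers the connected sums of two or more copies of $\mathbb{CP}^2$. We do not treat simply connected manifolds with $b_2\leq1$, manifolds with nontrivial perfect fundamental group, or the metrics excluded by (T). Nor do we claim irreducible solutions when the intersection form is indefinite.

Section \ref{sec:pre} contains the compactness statement below $2c_\infty$ and the lower bounds for the minimax levels. In Section \ref{sec:one} we estimate the energy of a pair and prove Theorem \ref{thm:1}. Theorem \ref{thm:2} is proved in Section \ref{sec:two}, and a local convergence lemma is deferred to the appendix.

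\section{Preliminaries}\label{sec:pre}
We identify $\R^4$ with the quaternions $\HH$, the group $\SU$ with the unit quaternions, and $\mathfrak{su}(2)$ with $\im\HH$. The three components of the constant $\im\HH$-valued form
\[ \Theta:=d\bar x\wedge dx \]
are an orthogonal basis of $\Lambda^-\R^4$, all of the same length. We write $\|\cdot\|_q$ for the $L^q$-norm and $[a\wedge b]=a\wedge b+b\wedge a$ for $1$-forms. The $L^2$-norm of $2$-forms and the $L^4$-norm of $1$-forms are conformally invariant. Recall that $\SU$-bundles over $M$ are classified by their Chern number. A connection is called \emph{trivial} if it vanishes in some smooth trivialization. By an \emph{instanton} we mean an anti-self-dual connection with Chern number $1$.

We shall use four results from the literature.

\begin{prop}[Uhlenbeck \cite{U1,U2}]\label{prop:U}\mbox{}
 \begin{itemize}
  \item[(i)] A connection on the unit ball of $\R^4$ with $\|F_A\|_2$ sufficiently small has a gauge in which $d^*A=0$ and $\|A\|_{W^{1,2}}\leq C\|F_A\|_2$.
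  \item[(ii)] A smooth Yang--Mills connection of finite energy on $\R^4$ extends to a smooth Yang--Mills connection on a bundle over $S^4$.
  \item[(iii)] On a closed three-manifold, a sequence of connections with curvature bounded in $L^2$ has a subsequence which converges weakly in $W^{1,2}$ after gauge transformations.
 \end{itemize}
\end{prop}

\begin{prop}[Gursky--Kelleher--Streets \cite{GKS}]\label{prop:gap}
 For an $\SU$ Yang--Mills connection on the round $S^4$, each of the numbers $\|F^+\|_2^2$ and $\|F^-\|_2^2$ is either zero or at least $c_\infty$.
\end{prop}

\begin{prop}[Taubes \cite{T82}; see also {\cite[Sections 7.2 and 8.2]{DK}}]\label{prop:taubes}
 Assume (A) and let $p\in M$. There are numbers $0<2\eps_n<r_n\to0$ and smooth connections $A_n$, $A_n^0$ on the bundle with Chern number $1$ such that
 \begin{itemize}
  \item[(i)] $A_n$ is an instanton, and $A_n^0$ is trivial over $M\setminus B_{r_n}(p)$;
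  \item[(ii)] $\|F^+_{A_n^0}\|_2+\|A_n-A_n^0\|_4\to0$;
  \item[(iii)] in normal coordinates at $p$ for the metric $\eps_n^{-2}g$, and up to gauge, $A_n$ converges in $C^\infty_{loc}(\R^4)$ to the standard instanton, whose curvature is $(1+|x|^2)^{-2}\Theta$.
 \end{itemize}
\end{prop}

\begin{prop}[B\"ar \cite{Ba}]\label{prop:baer}
 On a connected four-manifold, the zero set of a nontrivial solution of a generalized Dirac equation has Hausdorff dimension at most $2$.
\end{prop}

The last result applies to harmonic forms, and also to the curvature of an instanton, since $(d_A+d_A^*)F_A=0$. Condition (A) is not needed in the rest of this section.

\subsection{Energy functional and minimax principle}
Let $\mA$ be the space of $W^{1,2}$ connections on the trivial bundle over $M$. The functional $J$ is smooth on $\mA$, and \eqref{eq:cw} gives
\begin{equation}\label{eq:half}
 J(A)=2\|F_A^+\|_2^2=2\|F_A^-\|_2^2\qquad\text{for }A\in\mA .
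\end{equation}
Following \cite{T84}, we equip $\mA$ with the gauge-invariant metric $\|a\|_A^2=\|\nabla_Aa\|_2^2+\|a\|_2^2$. The inequalities of Kato and Sobolev give $\|a\|_4\leq C\|a\|_A$ with $C$ independent of $A$. Hence $\|\cdot\|_A$ is equivalent to the $W^{1,2}$-norm, uniformly for $A$ in bounded subsets of $L^4$, and a curve of finite length stays in such a subset. It follows that the locally Lipschitz vector field
\[ A\longmapsto-\frac{\nabla J(A)}{1+\|\nabla J(A)\|_A} \]
generates a global flow $\varphi_t$. This flow commutes with smooth gauge transformations and fixes the flat connections. A Palais--Smale sequence at level $c$ is a sequence with $J(A_n)\to c$ and $\|\nabla J(A_n)\|_{A_n}\to0$.

\begin{lem}[Compactness]\label{lem:PS}
 If there is a Palais--Smale sequence at a level $c<2c_\infty$, then \eqref{eq:ym} has a smooth solution with energy $c$.
\end{lem}
\begin{proof}
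By density we may assume that the $A_n$ are smooth. Take $\eps_0$ from Lemma \ref{lem:local}, and let $\rho_n$ be the largest $\rho\leq1$ such that $A_n$ has energy at most $\eps_0$ in every ball of radius $\rho$. We pass to a subsequence for which $\rho_n$ converges. If the limit is positive, we put $X=M$. Otherwise we choose a ball $B_{\rho_n}(p_n)$ with energy exactly $\eps_0$, use normal coordinates at $p_n$ for $\rho_n^{-2}g$, and put $X=\R^4$. This rescaling leaves $\|\nabla_Aa\|_2$ unchanged and increases $\|a\|_2$, so the Palais--Smale property is preserved.

In both cases, Lemma \ref{lem:local} applies on each ball of a countable cover of $X$. Along a diagonal subsequence we obtain local connection forms $A_n^i$ converging in $W^{1,2}_{loc}$ to smooth solutions $A^i$. The transition functions satisfy $du_n^{ij}=u_n^{ij}A_n^j-A_n^iu_n^{ij}$. They are therefore bounded in $W^{1,4}_{loc}$, and we may assume that they converge weakly and almost everywhere. The limits form a cocycle and satisfy the same relation with $A^i$ and $A^j$, so they are smooth. This defines a smooth Yang--Mills connection $A$ on a bundle over $X$, and
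\[ |F^\pm_{A_n}|^2\to|F_A^\pm|^2\qquad\text{in }L^1_{loc}(X). \]

If $X=\R^4$, then $A$ has energy $\eps_0$ in the unit ball, while $\|F_A^\pm\|_2^2\leq c/2<c_\infty$ by \eqref{eq:half}. This contradicts Propositions \ref{prop:U}(ii) and \ref{prop:gap}. Thus $X=M$ and $\|F_A^\pm\|_2^2=c/2$. By \eqref{eq:cw}, the limit bundle is trivial.
\end{proof}

Let $\Sigma$ be $S^1$ or $S^2$. We call an $\SU$-bundle $\PP\to M\times\Sigma$ \emph{admissible} if its restrictions $\PP_\sigma$ to $M\times\{\sigma\}$ are trivial. A \emph{family} on $\PP$ assigns to each $\sigma\in\Sigma$ a $W^{1,2}$ connection $\gamma(\sigma)$ on $\PP_\sigma$, continuously with respect to trivializations of $\PP$ over $M\times U$, for small open sets $U\subset\Sigma$. We set
\[ c(\PP)=\inf_\gamma\max_{\sigma\in\Sigma}J(\gamma(\sigma)). \]
We define $c_*(\PP)$ in the same way, using only those families which contain a trivial connection. By a partition of unity on $\Sigma$, both infima may be computed with smooth families.

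\begin{prop}\label{prop:minimax}
 Let $c$ be one of the numbers $c(\PP)$, $c_*(\PP)$. If $c<2c_\infty$, then \eqref{eq:ym} has a smooth solution with energy $c$.
\end{prop}
\begin{proof}
Suppose that there is no Palais--Smale sequence at level $c$. Then there is $\eps>0$ such that $\|\nabla J(A)\|_A\geq\eps$ whenever $|J(A)-c|\leq\eps$. For large $t$, the map $\varphi_t$ sends $\{J\leq c+\eps\}$ into $\{J\leq c-\eps\}$. Being gauge equivariant and fixing trivial connections, it preserves both classes of families. This contradicts the definition of $c$, and Lemma \ref{lem:PS} gives the solution.
\end{proof}

\subsection{Families with small energy}
To bound the minimax levels from below, we use the quaternionic line bundle $E=M\times\HH$. Here $\SU$ acts from the left and scalars act from the right. Let $\mu(A)\geq0$ be the first eigenvalue of $\nabla_A^*\nabla_A$ on sections of $E$. Fixing a gauge by means of a first eigensection is a device from lattice gauge theory \cite{VW}.

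\begin{lem}\label{lem:eigen}
 Let $b_1(M)=0$. There are $\eps_1>0$ and $C_1\geq1$ such that the following holds for smooth $A\in\mA$ with $J(A)\leq\eps_1$ and $\mu(A)\leq\eps_1$.
 \begin{itemize}
  \item[(i)] A nonzero first eigensection has no zeros.
  \item[(ii)] $\mu(A)\leq C_1J(A)$, and $A$ is gauge equivalent to a form $a$ with $\|a\|_4^2\leq C_1J(A)$.
 \end{itemize}
 If $M$ is simply connected, then moreover $\mu(A)\to0$ as $J(A)\to0$.
\end{lem}
\begin{proof}
Write $\mu=\mu(A)$ and $J=J(A)$. Let $s$ be a first eigensection such that $|s|^2$ has mean value $1$, and let $\psi=\nabla_As$. Since $d^*d|s|\leq\mu|s|$ weakly, Moser iteration gives $\|s\|_\infty\leq C$. We have $d_A\psi=F_As$, $d_A^*\psi=\mu s$ and $\|\psi\|_2^2=\mu\operatorname{vol}M$. The Weitzenb\"ock formula for $E$-valued $1$-forms therefore yields
\[ \|\nabla_A\psi\|_2^2+\|\psi\|_2^2\leq C(J+\mu)+C\sqrt J\,\|\psi\|_4^2 . \]
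For small $\eps_1$ the last term can be absorbed, and we get $\bigl\||\psi|\bigr\|^2_{W^{1,2}}\leq C(J+\mu)$. Now $d^*d|s|^2=2\mu|s|^2-2|\psi|^2$. By Green's formula and Hardy's inequality,
\[ \bigl||s(p)|^2-1\bigr|\leq C\int_M\frac{\mu+|\psi|^2}{\operatorname{dist}(p,\cdot)^2}\,dV_g\leq C(J+\mu)\qquad\text{for all }p\in M. \]
Thus $|s|\geq\frac12$ if $\eps_1$ is small, which proves (i).

Define an $\HH$-valued $1$-form $\alpha$ by $\nabla_As=s\alpha$. Then $\|\alpha\|_4^2\leq C\eps_1$ and, in an orthonormal frame,
\[ |d\alpha+\alpha\wedge\alpha|=|F_A|,\qquad d^*\alpha=\mu+\sum_j\alpha_j^2 . \]
Integration of the second identity gives $\mu\leq C\|\alpha\|_4^2$. Since there are no harmonic $1$-forms,
\[ \|\alpha\|_4\leq C\bigl(\|d\alpha\|_2+\|d^*\alpha\|_2\bigr)\leq C\bigl(\sqrt J+\|\alpha\|_4^2\bigr). \]
Hence $\|\alpha\|_4^2\leq CJ$ for small $\eps_1$. The connection form in the gauge $s/|s|$ is $\im\alpha$, so (ii) follows.

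Finally, let $M$ be simply connected and $J(A_n)\to0$. Cover $M$ by finitely many small convex balls. Proposition \ref{prop:U}(i) provides unit sections $s_n^i$ over these balls with $\|\nabla_{A_n}s_n^i\|_4\to0$. Their transition functions satisfy $\|du_n^{ij}\|_4\to0$, so along a subsequence they converge in $L^2$ to a constant cocycle. As $\pi_1(M)=1$, we may multiply the $s_n^i$ by constants and achieve $u_n^{ij}\to1$. Let $(\phi_i)$ be a subordinate partition of unity and $s_n=\sum_i\phi_is_n^i$. On the $j$-th ball, both $s_n-s_n^j$ and
\[ \nabla_{A_n}s_n=\sum_i\phi_i\nabla_{A_n}s_n^i+\sum_id\phi_i\,(s_n^i-s_n^j) \]
tend to zero in $L^2$. Therefore $\mu(A_n)\to0$ along this subsequence, which proves the last assertion.
\end{proof}

\begin{prop}\label{prop:lower}
 Let $\PP\to M\times\Sigma$ be admissible.
 \begin{itemize}
  \item[(a)] If $\Sigma=S^1$ and $\langle c_2(\PP),[Y\times S^1]\rangle\neq0$ for some closed oriented hypersurface $Y\subset M$, then $c(\PP)>0$.
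  \item[(b)] If $b_1(M)=0$ and $c_2(\PP)\neq0$ in $H^4(M\times\Sigma;\Z)$, then $c_*(\PP)>0$.
  \item[(c)] If $M$ is simply connected and $c_2(\PP)\neq0$, then $c(\PP)>0$.
 \end{itemize}
\end{prop}
\begin{proof}
(a) Let $\cs$ be the $\R/\Z$-valued Chern--Simons invariant of connections over $Y$. It is constant on each of the finitely many components of the representation variety of $Y$. So there is $\tau\in\R/\Z$ which is not the invariant of a flat connection. For a smooth family $\gamma$, the map $\sigma\mapsto\cs(\gamma(\sigma)|_Y)$ has degree $\pm\langle c_2(\PP),[Y\times S^1]\rangle$ by the Chern--Weil formula, and hence takes the value $\tau$.

If $c(\PP)=0$, we thus find smooth $A_n$ with $J(A_n)\to0$ and $\cs(A_n|_Y)=\tau$. In a collar $Y\times[0,1]$, choose $t_n$ such that the restriction $B_n$ of $A_n$ to $Y\times\{t_n\}$ has $\|F_{B_n}\|_2\to0$. By Stokes' theorem, $\cs(B_n)$ differs from $\tau$ by at most $CJ(A_n)$. By Proposition \ref{prop:U}(iii), a subsequence of $(B_n)$ converges, up to gauge, to a flat connection, weakly in $W^{1,2}$ and strongly in $L^4$. The Chern--Simons integral passes to this limit, contrary to the choice of $\tau$.

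(b), (c) If the level in question is zero, there is a smooth family $\gamma$ such that $J(\gamma(\sigma))\leq\eps_1/(2C_1)$ for all $\sigma$, and $\mu(\gamma(\sigma))\leq\eps_1$ for at least one $\sigma$. In case (b) this holds at the trivial connection, and in case (c) we use the last assertion of Lemma \ref{lem:eigen}. By part (ii) of that lemma, the continuous function $\mu\circ\gamma$ omits the interval $(\eps_1/2,\eps_1]$. As $\Sigma$ is connected, $\mu\circ\gamma\leq\eps_1/2$ everywhere.

By part (i), evaluation at a point of $M$ is injective on each first eigenspace. These spaces therefore have quaternionic dimension one, and they form a vector bundle of real rank $4$ over $\Sigma$. Since $\dim\Sigma<4$, this bundle has a section without zeros. Again by (i), we obtain a continuous section of $\PP\times_{\SU}\HH$ without zeros on $M\times\Sigma$. Hence $c_2(\PP)=0$, a contradiction.
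\end{proof}

\section{A non-minimal solution for every metric}\label{sec:one}
From now on (A) is assumed. In view of Section \ref{sec:pre}, we have to construct a family with energy below $2c_\infty$ on a topologically nontrivial bundle.

\subsection{Asymptotic estimates}
Let $A$ be an instanton on a bundle $P$. A \emph{frame} $\xi$ at $p\in M$ consists of an oriented orthonormal basis of $T_pM$ and a point of $P_p$. It determines normal coordinates $x\in\HH$ and, by radial parallel transport, a trivialization of $P$ near $p$. Let $a$ be the connection form of $A$ in this trivialization. We define the interaction coefficient
\[ I_A(\xi):=\langle F_a(0),\Theta\rangle , \]
and call $\xi$ \emph{attracting} if $I_A(\xi)>0$. Write $r=|x|$, and fix $K\geq1$ such that the coordinates are defined for $r\leq1/K$ and satisfy there
\begin{equation}\label{eq:K}
 |g_{ij}-\delta_{ij}|\leq Kr^2,\quad|a|\leq Kr,\quad|F_a|\leq K,\quad|F_a-F_a(0)|\leq Kr .
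\end{equation}
The constant $K$ is controlled by the local geometry and by bounds for $|F_A|$ and $|\nabla_AF_A|$ near $p$.

Let $u=x/|x|$ and $\vartheta=\bar u\,du$. Choose a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$, and put $\chi_\rho(r)=\chi(r/\rho)$. For small $\lambda>0$ we set
\[ \delta=\lambda^{1/3},\qquad w_\lambda=\frac{\lambda^2}{\lambda^2+r^2},\qquad b=\chi_\delta w_\lambda\vartheta , \]
and define
\[ A^{\xi,\lambda}=(1-\chi_\lambda)a+b\quad\text{for }0<r\leq\delta,\qquad A^{\xi,\lambda}=A\quad\text{outside }B_\delta(p). \]
For $r<\lambda/2$ we have
\[ A^{\xi,\lambda}=\bar u\,\frac{\im(x\,d\bar x)}{\lambda^2+r^2}\,u+\bar u\,du . \]
Thus $A^{\xi,\lambda}$ is a smooth connection on the bundle $P^\xi$ obtained by regluing $P$ near $p$ with the transition function $u$. This bundle does not depend on $\lambda$.

The construction can be carried out with parameters. Let $\PP_0\to M\times\Sigma$ be a bundle with a smooth family of instantons $A_\sigma$, and let $\xi_\sigma$ be a smooth family of frames at points $f(\sigma)\in M$. The reglued bundles then form a bundle $\PP\to M\times\Sigma$, and
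\begin{equation}\label{eq:c2}
 c_2(\PP)=c_2(\PP_0)\pm\mathrm{PD}[G_f],\qquad G_f:=\{(f(\sigma),\sigma):\sigma\in\Sigma\},
\end{equation}
where PD denotes Poincar\'e duality. Indeed, $c_2$ is the Euler class of the associated $\HH$-bundle. For $\PP_0$, choose a transverse section which equals $1$ near $G_f$ in the trivialization given by the frames. Multiply it by a function which is positive off $G_f$ and equals $r$ near $G_f$. In the new trivialization the result is $x$, so it is a transverse section for $\PP$ whose only additional zeros form $G_f$. The same argument shows that $P^\xi$ has Chern number $0$ or $2$.

The next lemma is a version of an estimate of Taubes \cite{T84}. We give the proof, since we need uniform constants.

\begin{lem}[Energy estimate]\label{lem:energy}
 There are $\lambda_1,C>0$, depending only on $K$, such that $P^\xi$ is trivial and
 \[ \bigl|J(A^{\xi,\lambda})-2c_\infty+2\pi^2I_A(\xi)\lambda^2\bigr|\leq C\lambda^{7/3}\qquad\text{for }0<\lambda\leq\lambda_1 . \]
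\end{lem}
\begin{proof}
Let $\pi_0^-$ and $\pi_g^-$ be the anti-self-dual projections for the Euclidean metric and for $g$. From $\bar x\,dx=r\,dr+r^2\vartheta$ and $d\vartheta=-\vartheta\wedge\vartheta$ we get
\[ \Theta=2r\,dr\wedge\vartheta-r^2\vartheta\wedge\vartheta . \]
The Euclidean star operator exchanges forms containing $dr$ with tangential forms, and $\Theta$ is anti-self-dual. Hence $\pi_0^-(dr\wedge\vartheta)=\Theta/(4r)$ and $\pi_0^-(\vartheta\wedge\vartheta)=-\Theta/(2r^2)$. With $w=\chi_\delta w_\lambda$ we have
\[ F_b=w'\,dr\wedge\vartheta-w(1-w)\,\vartheta\wedge\vartheta . \]
Since $rw_\lambda'=-2w_\lambda(1-w_\lambda)$, it follows that $r^2|F_b|\leq Cw_\lambda$ and
\[ \pi_0^-F_b=\frac{rw'+2w(1-w)}{4r^2}\,\Theta
 =\frac{r\chi_\delta'w_\lambda+2\chi_\delta(1-\chi_\delta)w_\lambda^2}{4r^2}\,\Theta . \]
This form is supported in $\delta/2\leq r\leq\delta$, where it differs by at most $C\lambda^4\delta^{-6}\leq Cw_\lambda$ from
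\[ G:=\frac{\lambda^2\chi_\delta'(r)}{4r^3}\,\Theta . \]

In $B_\delta(p)$, the curvature of $A^{\xi,\lambda}$ equals
\[ F_{(1-\chi_\lambda)a}+F_b+(1-\chi_\lambda)[a\wedge b]. \]
By \eqref{eq:K}, the difference $F_{(1-\chi_\lambda)a}-F_a$ is bounded. It is supported in $r\leq\lambda$, where $w_\lambda\geq\frac12$. Moreover, $|[a\wedge b]|\leq Cw_\lambda$ and $|(\pi_g^--\pi_0^-)F_b|\leq Cr^2|F_b|\leq Cw_\lambda$. Altogether,
\[ F^-_{A^{\xi,\lambda}}=F_a+G+R\quad\text{in }B_\delta(p),\qquad\text{with }|R|\leq Cw_\lambda . \]
We have
\[ \int_{B_\delta}\bigl(|R|+|R|^2\bigr)\leq C\lambda^2\delta^2=C\lambda^{8/3},\qquad
 \int|G|^2\leq C\lambda^4\delta^{-4}=C\lambda^{8/3}, \]
as well as $\int|G|\leq C\lambda^2$. Furthermore,
\[ \int_{\R^4}G\,d^4x=\frac{2\pi^2\lambda^2}{4}\int_0^\delta\chi_\delta'\,dr\;\Theta=-\frac{\pi^2\lambda^2}{2}\,\Theta . \]
Using \eqref{eq:K} once more, we find
\[ 2\int\langle F_a,G\rangle_g\,dV_g=-\pi^2I_A(\xi)\lambda^2+O(\delta\lambda^2). \]
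As $\|F_A^-\|_2^2=c_\infty$, this gives
\[ \|F^-_{A^{\xi,\lambda}}\|_2^2=c_\infty-\pi^2I_A(\xi)\lambda^2+O(\lambda^{7/3}). \]
For small $\lambda$ the right-hand side is less than $2c_\infty$. By \eqref{eq:cw}, the Chern number of $P^\xi$ cannot be $2$, so it is $0$. The estimate now follows from \eqref{eq:half}.
\end{proof}

Next we show that attracting frames can be carried around every homology class.

\begin{lem}\label{lem:loop}
 Every instanton $A$ has attracting frames. Given such a frame $\xi_0$ and $z\in H_1(M;\Z)$, there is a smooth loop of attracting frames through $\xi_0$ whose projection to $M$ represents $z$.
\end{lem}
\begin{proof}
Let $Z=\{F_A=0\}$. We first show that the attracting frames at a point $p\notin Z$ form a nonempty connected set. Fix a frame at $p$. Every other frame is obtained by a change of coordinates $x=\ell y\bar m$ and a change of gauge by $q$, with unit quaternions $\ell,m,q$. Since $d\bar y\wedge dy=\bar m\Theta m$, its interaction coefficient is $S(q\bar m)$, where
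\[ S(v)=\langle F_a(0),v\Theta\bar v\rangle,\qquad v\in\HH . \]
The quadratic form $S$ has mean value zero on $S^3$. It is not identically zero, because $F_a(0)$ is a nonzero element of $\Lambda^-\otimes\im\HH$ and $\mathrm{SO}(3)$ spans the real $3\times3$ matrices. The set $\{S>0\}\subset S^3$ is therefore nonempty, and it deformation retracts onto the unit sphere of the positive subspace of $S$. So it is either connected or consists of two components exchanged by $v\mapsto-v$. Since $(\ell,m,q)$ and $(-\ell,-m,q)$ describe the same frame, the claim follows.

By Proposition \ref{prop:baer}, the closed set $Z$ has zero three-dimensional Hausdorff measure. If $p,p'\notin Z$ lie in a coordinate ball, the cones over $Z$ with vertices $p$ and $p'$ are thus Lebesgue null sets. Hence $p$ and $p'$ are joined by a broken segment which misses $Z$. It follows that $z$ is represented by a loop in $M\setminus Z$ through the base point of $\xi_0$.

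Being attracting is an open condition, so this loop can be divided into finitely many arcs, each of which lifts to attracting frames. By the first part, we can join consecutive lifts within the fibers, and join the two ends to $\xi_0$. A smooth approximation of the resulting loop has the required properties.
\end{proof}

For torsion classes we also need to know that a pair can annihilate without reaching the level $2c_\infty$. Note that multiplying $g$ by a constant changes neither $J$ nor \eqref{eq:ym}.

\begin{lem}\label{lem:annihilate}
 After multiplying $g$ by a suitable constant, there exist an instanton $A$, an attracting frame $\xi_0$ and $\lambda_0>0$ with the following property. For each $\lambda\in(0,\lambda_0]$, the connection $A^{\xi_0,\lambda}$ is joined to a trivial connection by a path in $\{J<2c_\infty\}$.
\end{lem}
\begin{proof}
Take $A_n$ and $A_n^0$ from Proposition \ref{prop:taubes}, and perform the gluing with respect to $\eps_n^{-2}g$. By (iii), there are frames $\xi_n$ at $p$ with $I_{A_n}(\xi_n)\to|\Theta|^2=24$, for which \eqref{eq:K} holds with $K$ independent of $n$. Lemma \ref{lem:energy} gives $\lambda_0\in(0,1)$ such that, for all large $n$,
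\[ J(A_n^{\xi_n,\lambda})\leq2c_\infty-\lambda^2\qquad\text{for }0<\lambda\leq\lambda_0 . \]
It is thus enough to join $D_0:=A_n^{\xi_n,\lambda_0}$ to a trivial connection for one large $n$. We put $\kappa=\lambda_0^2/4$, so that $J(D_0)\leq2c_\infty-4\kappa$.

\textbf{Step 1}: We localize the pair. Let $a_n=A_n-A_n^0$. Choose a cutoff function $\zeta$ with $\zeta=0$ on the $g$-ball $B_{\eps_n}(p)$, $\zeta=1$ outside $B_{2\eps_n}(p)$ and $\|d\zeta\|_4\leq C$. Put $D_t=D_0-t\zeta a_n$ for $t\in[0,1]$. Outside $B_{\eps_n}(p)$ we have $D_0=A_n$, and there
\[ F_{D_t}=(1-t\zeta)F_{A_n}+t\zeta F_{A_n^0}-t\,d\zeta\wedge a_n-t\zeta(1-t\zeta)\,a_n\wedge a_n . \]
By Proposition \ref{prop:taubes}(ii), $\|F^+_{D_t}-F^+_{D_0}\|_2\to0$ as $n\to\infty$, uniformly in $t$. In view of \eqref{eq:half}, we have $J(D_t)\leq2c_\infty-3\kappa$ for large $n$.

The connection $D_1$ is trivial outside $B_{r_n}(p)$. Since the Chern number is zero, the corresponding trivialization extends over $M$. So we may regard $D_1$ as a $1$-form supported in $\overline{B_{r_n}(p)}$.

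Let $J_0$ denote the Euclidean energy. Fix a normal coordinate ball $V$ about $p$, independent of $n$, so small that
\begin{equation}\label{eq:compare}
 |J-J_0|\leq\frac{\kappa}{2c_\infty}\min\{J,J_0\}\qquad\text{on forms supported in }V .
\end{equation}
For large $n$, the form $D_1$ has compact support in $V$, and $J_0(D_1)\leq2c_\infty-2\kappa$.

\textbf{Step 2}: We view $D_1$ as a connection on the round sphere $S^4=\R^4\cup\{\infty\}$, where the energy is $J_0$. Let $\mathcal O$ be the component of $\{J_0<2c_\infty-\kappa\}$ containing $D_1$, in the space of $W^{1,2}$ connections on $S^4$. The flow line of $D_1$ on $S^4$ stays in $\mathcal O$ and contains a Palais--Smale sequence. By Lemma \ref{lem:PS} for $S^4$, Proposition \ref{prop:gap} and \eqref{eq:half}, the level of this sequence is zero.

Hence $\mathcal O$ contains smooth connections of arbitrarily small energy. By Lemma \ref{lem:eigen}, such a connection is gauge equivalent to a form $a$ with $\|a\|_4$ small. Since $F_{ta}=tF_a-t(1-t)\,a\wedge a$, the segment from $a$ to $0$ has small energy as well. Therefore $\mathcal O$ contains a trivial connection $h^{-1}dh$. After a homotopy of $h$, we may assume that $h$ is constant near $\infty$.

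\textbf{Step 3}: Smooth forms with compact support in $\R^4$ are dense in $W^{1,2}(S^4)$. So $D_1$ and $h^{-1}dh$ are joined in $\mathcal O$ by a polygon of such forms, all supported in one ball. Dilations preserve $J_0$. We first shrink $D_1$ continuously by dilations until the equally dilated polygon is supported in $V$, and then follow that polygon. Extended by zero, this is a path of connections on $M$ which ends at a trivial connection. By \eqref{eq:compare}, it stays in $\{J<2c_\infty\}$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:1}}
We choose the data according to two cases.
\begin{itemize}
 \item[(a)] If $b_1(M)>0$, let $Y$ be a regular level set of a smooth map $M\to S^1$ which is not null-homotopic, and choose $z\in H_1(M;\Z)$ with $Y\cdot z\neq0$. Let $A$ be an instanton given by Proposition \ref{prop:taubes}, and $\xi_0$ an attracting frame.
 \item[(b)] If $b_1(M)=0$, choose any $z\neq0$ in $H_1(M;\Z)$. Rescale $g$ and take $A$ and $\xi_0$ as in Lemma \ref{lem:annihilate}.
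\end{itemize}
Lemma \ref{lem:loop} provides a smooth loop $(\xi_\sigma)_{\sigma\in S^1}$ of attracting frames through $\xi_0$ whose projection $f:S^1\to M$ represents $z$. We apply the gluing construction to the constant family $A$ on the pull-back $\PP_0$ of $P$ to $M\times S^1$, and obtain a bundle $\PP$. Along the loop, $K$ is bounded and $I_A$ has a positive minimum. By Lemma \ref{lem:energy}, $\PP$ is admissible, and for small $\lambda$ the family $\gamma(\sigma)=A^{\xi_\sigma,\lambda}$ satisfies
\begin{equation}\label{eq:below}
 \max_{\sigma\in S^1}J(\gamma(\sigma))<2c_\infty .
\end{equation}
The class $c_2(\PP_0)$ is Poincar\'e dual to $\pm[\{p\}\times S^1]$. By \eqref{eq:c2}, the Poincar\'e dual of $c_2(\PP)$ therefore projects to $\pm z\in H_1(M;\Z)$. In particular, $c_2(\PP)\neq0$.

In case (a) we get $\langle c_2(\PP),[Y\times S^1]\rangle=\pm Y\cdot z\neq0$. Proposition \ref{prop:lower}(a) and \eqref{eq:below} then give
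\[ 0<c(\PP)<2c_\infty . \]

In case (b) we insert into $\gamma$, at the parameter value of $\xi_0$, the path from Lemma \ref{lem:annihilate} followed by its reverse. This is done in a trivialization over a short arc of $S^1$, so the bundle $\PP$ is unchanged. The new family contains a trivial connection and still satisfies \eqref{eq:below}. By Proposition \ref{prop:lower}(b),
\[ 0<c_*(\PP)<2c_\infty . \]

In both cases, Proposition \ref{prop:minimax} yields a smooth solution of \eqref{eq:ym} with energy in $(0,2c_\infty)$. By \eqref{eq:half}, neither $F^+$ nor $F^-$ vanishes identically. If the holonomy were contained in a circle subgroup, the curvature would be given by a real harmonic $2$-form with nonzero self-dual part. This is excluded by (A), so the solution is irreducible. \qed

\section{The simply connected case}\label{sec:two}
In this section $M$ is simply connected, satisfies (A) and has $b_2(M)\geq2$. By Donaldson's theorem \cite{Do}, the intersection form is diagonalizable over $\Z$. In particular, there are classes $e$ with $e^2=-1$. We begin with the genericity of (T). Statements of this kind, and the method of proof, are due to Honda \cite{Ho}; we need a version for a fixed cohomology class.

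\begin{lem}\label{lem:generic}
 The set of metrics satisfying (T) is open and dense.
\end{lem}
\begin{proof}
The set is open because harmonic representatives depend continuously on the metric in the $C^1$ topology. To prove density, fix $g$ and $e$ with $e^2=-1$. Let $\omega$ be the harmonic representative of $e$ and $Z$ its zero set. By Proposition \ref{prop:baer}, $M\setminus Z$ is dense.

For a small section $m$ of $\operatorname{Hom}(\Lambda^-,\Lambda^+)$, let $g_m$ be the metric with the volume form of $g$ whose anti-self-dual forms are the graph of $m$ (see \cite[Section 1.1]{DK}). The $g_m$-harmonic representative $\omega_m$ of $e$ depends smoothly on $m$. By (A), it satisfies $\omega_m^+=m(\omega_m^-)$, where the splitting refers to $g$.

Also by (A), the map $d^+:\Omega^1\to\Omega^+$ is onto. Since $\|d^+a\|_2=\|d^-a\|_2$, the form $d^+a$ determines $da$. Explicitly, $da=T(d^+a)$ with $T=dd^*(d^+d^*)^{-1}$. The operator $T$ is bounded on $C^{0,1/2}$ by the Schauder estimates, and its kernel is smooth off the diagonal. The derivative of $\omega_m$ at $0$ in the direction $m$ is $T(m(\omega))$, and $m(\omega)$ can be any self-dual form $\phi$ with compact support in $M\setminus Z$.

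Let $p\in Z$. We claim that the values $(T\phi)(p)$ for these $\phi$ fill $\Lambda_p^-$. Otherwise there is $v\in\Lambda_p^-\setminus\{0\}$ such that the distribution $\ell(\phi)=\langle v,(T\phi)(p)\rangle$ vanishes on $M\setminus Z$. As $\ell$ is smooth away from $p$, it is supported at $p$. Being bounded on $C^{0,1/2}$, it then depends only on $\phi(p)$. Choose a $1$-form $a$ with $da(p)=v$. Then $\phi=d^+a$ vanishes at $p$, whereas $\ell(\phi)=|v|^2$. This contradiction proves the claim.

Since $Z$ is compact, there is a finite-dimensional space $W$ of sections $m$ such that $(m,p)\mapsto\omega_m^-(p)$ is transverse to the zero section for all $p\in M$ and all small $m\in W$. By Sard's theorem, $\omega_m^-$ is transverse for almost every small $m\in W$. The projection of the graph of $m$ onto $\Lambda^-$ is a bundle isomorphism, so these metrics $g_m$ satisfy (T).
\end{proof}

The connectedness used in Lemma \ref{lem:loop} does not suffice to choose attracting frames over a surface. We therefore work with an abelian instanton, whose stabilizer absorbs the obstruction.

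\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $g$ and $e$ be as in (T). Let $Q$ be the circle bundle with $c_1(Q)=e$, equipped with a connection whose curvature $i\omega$ is harmonic. Under $\mathrm U(1)\subset\SU$ it induces an anti-self-dual connection with Chern number $-e^2=1$, that is, an instanton $A$. By (T), the zero set $Z$ of $\omega$ is empty or a compact one-dimensional submanifold.

Since $b_2(M)\geq2$, there is $z\in H_2(M;\Z)\setminus\{0\}$ with $\langle e,z\rangle=0$, and $z\cdot z<0$ by (A). By the Hurewicz theorem and general position, $2z$ is represented by a smooth map $f:S^2\to M\setminus Z$. The bundle $f^*TM$ has $w_2=0$, so we can fix an oriented orthonormal trivialization of it. In this trivialization, contraction of the form indices defines
\[ v(\sigma)=\langle\omega(f(\sigma)),\Theta\rangle\in\im\HH,\qquad\sigma\in S^2 . \]
We have $v(\sigma)\neq0$, because $\omega(f(\sigma))$ is anti-self-dual and nonzero. The sets
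\[ H_\sigma=\bigl\{q\in\SU:\ qi\bar q=v(\sigma)/|v(\sigma)|\bigr\}, \]
on which $\mathrm U(1)$ acts from the right, form a circle bundle $H\to S^2$.

Choose a circle bundle $N\to S^2$ with $f^*Q\otimes N\cong H$. Let $\PP_0\to M\times S^2$ be the $\SU$-bundle induced by the tensor product of the pull-backs of $Q$ and $N$. Over each slice $M\times\{\sigma\}$, this tensor product is identified with $Q$ up to a constant phase. Constant phases preserve the connection, so $\PP_0$ carries a smooth family of instantons $A_\sigma$, each isomorphic to $A$.

Over the graph $G_f$, the bundle $\PP_0$ is $H\times_{\mathrm U(1)}\SU$. It has the smooth section $\sigma\mapsto[q,\bar q]$, which does not depend on the choice of $q\in H_\sigma$. Together with the trivialization of $f^*TM$, this section defines frames $\xi_\sigma$. In the frame $\xi_\sigma$, the curvature at $f(\sigma)$ is $qi\bar q\,\omega$. Consequently,
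\[ I_{A_\sigma}(\xi_\sigma)=|v(\sigma)|>0\qquad\text{for all }\sigma\in S^2 . \]
By Lemma \ref{lem:energy}, the reglued bundle $\PP$ is admissible, and the family $A_\sigma^{\xi_\sigma,\lambda}$ with small $\lambda$ shows that $c(\PP)<2c_\infty$.

Finally, $c_2(\PP_0)=-(e+c_1(N))^2$, so \eqref{eq:c2} gives
\[ \langle c_2(\PP),z\times[S^2]\rangle=-2\langle e,z\rangle\deg N\pm z\cdot f_*[S^2]=\pm2\,z\cdot z\neq0 . \]
Hence $c(\PP)>0$ by Proposition \ref{prop:lower}(c), and Proposition \ref{prop:minimax} yields a smooth solution with energy in $(0,2c_\infty)$. As in the proof of Theorem \ref{thm:1}, it is irreducible and neither self-dual nor anti-self-dual. Together with Lemma \ref{lem:generic}, this proves the theorem.
\end{proof}

\appendix
\section{A local compactness property}
We prove here the convergence statement used in Lemma \ref{lem:PS}. It belongs to the standard analysis of Yang--Mills sequences (compare \cite{Sed,T84,T88}). Let $B$ be the unit ball of $\R^4$.

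\begin{lem}\label{lem:local}
 There is $\eps_0>0$ with the following property. Let $g_n\to g_\infty$ be smoothly convergent metrics on $\overline B$ within $C^1$-distance $\eps_0$ of the Euclidean metric. Let $A_n$ be smooth connections on $\overline B$ with energy at most $\eps_0$ such that
 \[ \Bigl|\int_B\langle F_{A_n},d_{A_n}\phi\rangle\,dV_{g_n}\Bigr|\leq o(1)\bigl(\|\nabla_{A_n}\phi\|_2+\|\phi\|_2\bigr) \]
 uniformly for compactly supported $\phi\in W^{1,2}$. Then a subsequence converges in $W^{1,2}_{loc}(B)$, after gauge transformations, to a smooth Yang--Mills connection for $g_\infty$.
\end{lem}
\begin{proof}
By Proposition \ref{prop:U}(i), we may assume that $d^*A_n=0$ for the Euclidean metric, that $\|A_n\|_{W^{1,2}}\leq C\sqrt{\eps_0}$, and that $A_n\rightharpoonup A$ in $W^{1,2}$. The forms $b_n=A_n-A$ are bounded in $L^4$ and tend to zero in $L^2$. Approximating $A$ in $L^4$ by bounded forms, we see that $[A\wedge b_n]\to0$ in $L^2$. Moreover, $db_n$ and $b_n\wedge b_n$ tend to zero weakly in $L^2$.

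Let $\zeta\in C_c^\infty(B)$. Up to terms tending to zero in $L^2$, we have
\[ F_{A_n}=F_A+db_n+b_n\wedge b_n,\qquad d_{A_n}(\zeta^2b_n)=\zeta^2(db_n+2b_n\wedge b_n). \]
The hypothesis with $\phi=\zeta^2b_n$ therefore gives
\[ \int_B\zeta^2\langle db_n+b_n\wedge b_n,\;db_n+2b_n\wedge b_n\rangle\,dV_{g_n}\to0 . \]
Hence $\|\zeta\,db_n\|_2\leq C\|b_n\|_4\|\zeta b_n\|_4+o(1)$. Since $d^*b_n=0$, Sobolev's inequality yields
\[ \|\nabla(\zeta b_n)\|_2\leq C\|\zeta\,db_n\|_2+o(1)\leq C\sqrt{\eps_0}\,\|\nabla(\zeta b_n)\|_2+o(1), \]
with $C$ independent of $\zeta$. For small $\eps_0$ we conclude that $A_n\to A$ in $W^{1,2}_{loc}(B)$. The limit is a weak solution of the Yang--Mills equation, in Coulomb gauge and with small $W^{1,2}$-norm. Such a solution is smooth by elliptic regularity (see \cite{U2,Sed}).
\end{proof}

\begin{thebibliography}{00}

\bibitem{BL} A. Bahri and Y.Y. Li,
On a min-max procedure for the existence of a positive solution for certain scalar field equations in $\R^N$,
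{\em Rev. Mat. Iberoamericana} {\bf 6} (1990) 1--15.

\bibitem{Ba} C. B\"ar,
On nodal sets for Dirac and Laplace operators,
{\em Comm. Math. Phys.} {\bf 188} (1997) 709--721.

\bibitem{Bo} G. Bor,
Yang--Mills fields which are not self-dual,
{\em Comm. Math. Phys.} {\bf 145} (1992) 393--410.

\bibitem{DW} A. Dayaprema and A. Waldron,
Parabolic gap theorems for the Yang--Mills energy, preprint, 2024.

\bibitem{Do} S.K. Donaldson,
An application of gauge theory to four-dimensional topology,
{\em J. Differential Geom.} {\bf 18} (1983) 279--315.

\bibitem{DK} S.K. Donaldson and P.B. Kronheimer,
{\em The geometry of four-manifolds}, Oxford University Press, Oxford, 1990.

\bibitem{EW} G. \'Ev\'equoz and T. Weth,
Entire solutions to nonlinear scalar field equations with indefinite linear part,
{\em Adv. Nonlinear Stud.} {\bf 12} (2012) 281--314.

\bibitem{Gr} U. Gritsch,
Morse theory for the Yang--Mills functional via equivariant homotopy theory,
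{\em Trans. Amer. Math. Soc.} {\bf 352} (2000) 3473--3493.

\bibitem{GKS} M. Gursky, C.L. Kelleher and J. Streets,
A conformally invariant gap theorem in Yang--Mills theory,
{\em Comm. Math. Phys.} {\bf 361} (2018) 1155--1167.

\bibitem{Ho} K. Honda,
Transversality theorems for harmonic forms,
{\em Rocky Mountain J. Math.} {\bf 34} (2004) 629--664.

\bibitem{Ma} N.S. Manton,
Topology in the Weinberg--Salam theory,
{\em Phys. Rev. D} {\bf 28} (1983) 2019--2026.

\bibitem{Pa} T.H. Parker,
Non-minimal Yang--Mills fields and dynamics,
{\em Invent. Math.} {\bf 107} (1992) 397--420.

\bibitem{SS} L. Sadun and J. Segert,
Non-self-dual Yang--Mills connections with quadrupole symmetry,
{\em Comm. Math. Phys.} {\bf 145} (1992) 363--391.

\bibitem{Sed} S. Sedlacek,
A direct method for minimizing the Yang--Mills functional over $4$-manifolds,
{\em Comm. Math. Phys.} {\bf 86} (1982) 515--527.

\bibitem{Se} J.-P. Serre,
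{\em A course in arithmetic}, Springer-Verlag, New York, 1973.

\bibitem{SSU} L.M. Sibner, R.J. Sibner and K. Uhlenbeck,
Solutions to Yang--Mills equations that are not self-dual,
{\em Proc. Nat. Acad. Sci. U.S.A.} {\bf 86} (1989) 8610--8613.

\bibitem{T82} C.H. Taubes,
Self-dual Yang--Mills connections on non-self-dual $4$-manifolds,
{\em J. Differential Geom.} {\bf 17} (1982) 139--170.

\bibitem{T82b} C.H. Taubes,
The existence of a non-minimal solution to the $\SU$ Yang--Mills--Higgs equations on $\R^3$, I and II,
{\em Comm. Math. Phys.} {\bf 86} (1982) 257--320.

\bibitem{T84} C.H. Taubes,
Path-connected Yang--Mills moduli spaces,
{\em J. Differential Geom.} {\bf 19} (1984) 337--392.

\bibitem{T88} C.H. Taubes,
A framework for Morse theory for the Yang--Mills functional,
{\em Invent. Math.} {\bf 94} (1988) 327--402.

\bibitem{U1} K. Uhlenbeck,
Removable singularities in Yang--Mills fields,
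{\em Comm. Math. Phys.} {\bf 83} (1982) 11--29.

\bibitem{U2} K. Uhlenbeck,
Connections with $L^p$ bounds on curvature,
{\em Comm. Math. Phys.} {\bf 83} (1982) 31--42.

\bibitem{VW} J.C. Vink and U.-J. Wiese,
Gauge fixing on the lattice without ambiguity,
{\em Phys. Lett. B} {\bf 289} (1992) 122--126.

\bibitem{Wa} H.-Y. Wang,
The existence of nonminimal solutions to the Yang--Mills equation with group $\SU$ on $S^2\times S^2$ and $S^1\times S^3$,
{\em J. Differential Geom.} {\bf 34} (1991) 701--767.

\end{thebibliography}
\end{document}
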